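# Microcanonical particle number fluctuations in dilute Bose–Einstein condensates, derived from the full Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the statistics of the number of condensed atoms for $N$ bosons in a periodic box, in a sharp energy shell below the condensation energy. The Hamiltonian is not approximated, and the interaction is any short-range repulsive potential, hard spheres included. The results hold in the Gross–Pitaevskii regime and beyond it, up to boxes that exceed the healing length by a small power of $N$. By bounding an auxiliary microcanonical partition function we obtain the number of many-body levels with vanishing relative error, the non-Gaussian law of the condensate number, and its variance. The variance is of order $V^{4/3}$. As the interaction grows, its coefficient falls from the ideal gas value to exactly one half of that value.

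---

The fluctuations of the number $N_0$ of condensed atoms can now be measured [1]. The clouds are well isolated, and the observed variance lies below the canonical prediction, so the ensemble to study is the microcanonical one. See [2] for a review.

The ideal gas is well understood. An identity of Navez *et al.* [3] relates its microcanonical and canonical variances. In a box both are of order $V^{4/3}$, and the canonical limit law is not Gaussian [4].

With interactions the answer has depended on the approximation. Illuminati, Navez and Wilkens [5] extended the identity of [3] to model Hamiltonians that commute with $N_0$. For the spectrum of first order perturbation theory they found a microcanonical variance proportional to $V$. Bogoliubov theory gives $V^{4/3}$ [6] and a non-Gaussian law [7], and superfluid hydrodynamics gives the same scaling [8]. Idziaszek [9] carried the Bogoliubov calculation over to the microcanonical ensemble for $T\ll T_c$. All these treatments discard terms of the Hamiltonian, and it has been argued that the discarded terms change the scaling [10].

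The closest rigorous work is that of Deuchert, Nam and Napiórkowski [11]. They justified Bogoliubov theory at $T\sim T_c$ and found limit laws for $N_0$, for bounded mean-field potentials in the grand canonical ensemble. For the dilute gas in the Gross–Pitaevskii regime at such temperatures, the leading interaction term of the free energy and the condensate fraction are known [12]. At the next order we know only of upper bounds [13].

In this letter we start from the full Hamiltonian of the dilute gas and prove that, at any fixed $T/T_c\in(0,1)$,

$$
\langle\delta^2N_0\rangle_{mc}=\Big(\frac T\Delta\Big)^2\Bigg[\frac12\sum_{j\in\mathbb Z^3\setminus0}\Big(\frac1{|j|^4}+\frac1{(j^2+\kappa)^2}\Big)+O(L^{-1/50})\Bigg],\qquad \kappa=\frac{4a\rho_0N}{\pi L}. \tag{1}
$$

Here $L$ is the side of the box in units of the interparticle distance, $\Delta$ the lowest level spacing, $a$ the scattering length and $\rho_0$ the condensate fraction. The parameter $\kappa$ may tend to infinity. For $\rho_0=1$, Eq. (1) is the leading term of the Bogoliubov prediction [6,9]. What is new is that it is a theorem about the interacting gas, in every energy shell and with a macroscopic thermal cloud. The precise statements are Theorems 1 and 2.

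We take $\hbar^2/2m=k_B=1$ and $N=V=L^3$. On the torus of side $L$ let

$$
H=H_0+U=-\sum_i\nabla_i^2+\sum_{i<l}v(x_i-x_l).
$$

Our only assumption on the measurable radial function $v:\mathbb R^3\to[0,\infty]$, which may depend on $L$, is

$$
v(x)=0\quad\text{for } |x|>r_v:=\lambda L^{-2},\qquad \lambda:=L^{1/48}. \tag{2}
$$

Thus $a\le r_v$, and $Na/L$ can take any value up to $N^{1/144}$. The Gross–Pitaevskii regime is $Na/L=\mathrm{const}$. We define $H$ by its quadratic form. For hard cores, its resolvent, semigroup and finite-energy projections are extended by zero.

The scattering solution $f_0$ satisfies $(1-a/|x|)_+\le f_0\le1$, with equality on the left for $|x|>r_v$, and $\int(2|\nabla f_0|^2+vf_0^2)=g:=8\pi a$ [14].

Let $\beta=1/T$ lie in a fixed compact subset of $(\beta_c,\infty)$, where $\beta_c=\zeta(3/2)^{2/3}/4\pi$. With $p=2\pi j/L\neq0$ and $\bar n_p=(e^{\beta p^2}-1)^{-1}$, we use the ideal gas quantities

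$$
Z=\prod(1+\bar n_p),\quad E_\beta=\sum p^2\bar n_p,\quad \sigma_E^2=\sum p^4\bar n_p(1+\bar n_p),\quad \rho_0=1-\frac1V\sum\bar n_p .
$$

We also put $\Delta=(2\pi/L)^2$, so that $\kappa=2g\rho_0/\Delta$, and

$$
W=gV\Big(1-\frac{\rho_0^2}2\Big),\quad
D=\prod_{j\ne0}\frac{e^{\kappa/2j^2}}{\sqrt{1+\kappa/j^2}},\quad
N_*=\rho_0N+\frac T{2\Delta}\sum_{j\neq0}\frac{\kappa}{j^2(j^2+\kappa)} .
$$

The observable is $X=(N_0-N_*)/L^2$, with $N_0=a_0^*a_0$. It will be compared with

$$
X_\kappa=-\frac T{8\pi^2}\sum_{j\ne0}\Big[\frac{\xi_j^2-1}{j^2}+\frac{\xi_j'^2-1}{j^2+\kappa}\Big], \tag{3}
$$

where the $\xi_j,\xi_j'$ are independent standard normal variables.

The average $\langle\cdot\rangle_{mc}$ gives equal weight to the eigenstates of $H$ with energy in $(E_\beta-\delta,E_\beta]$. The width $\delta\ge\delta_0$ is arbitrary, with $\delta_0>0$ fixed. Here $\beta$ merely labels the energy.

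Let $\Pi_E=\mathbb 1(H\le E)$, $\Omega(E)=\operatorname{Tr}\Pi_E$ and $\omega_E=\Pi_E/\Omega(E)$. We work with $\omega_E$ for $|E-E_\beta|\le L$ and obtain shells by subtraction. The role of the auxiliary partition function of [5] is played by

$$
R(E,F)=\operatorname{Tr}\Pi_E\big(E-H-F(X)\big)=\operatorname{Tr}(E-H)_+-\Omega(E)\,\omega_E(F(X)). \tag{4}
$$

Here $F$ is a *test function*: it is real, $|F|\le1$, and its Lipschitz constant is at most one. We shall bound $R(E,0)$ from below and $R(E,F)$ from above. This does not require $N_0$ to commute with $H$.

Throughout, $L$ is large, $\Lambda=\ln L$ and $\varepsilon=\lambda^3L^{-1/6}=\lambda^{-5}$. We write $A\lesssim B$ for $A\le\Lambda^CB$, and $\tilde O$ for the corresponding order symbol. *Negligible* means smaller than every power of $1/L$. Constants are uniform in $v,\beta,E,F$.

Two elementary facts are used repeatedly. First, a state $|n\rangle$ with given momentum occupations and $N'$ atoms satisfies

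$$
\|a_{x_1}\cdots a_{x_k}|n\rangle\|^2\le V^{-k}\sum_{\sum k_p=k}\Big(\frac{k!}{\prod k_p!}\Big)^2\prod n_p^{k_p}\le k!\,(N'/V)^k. \tag{5}
$$

Second, a polynomial of degree at most four in Gaussian variables exceeds $\Lambda^4$ times its $L^2$ norm with negligible probability [15]. For a stationary polynomial field with frequencies $O(\Lambda)$, Bernstein's inequality and a union bound on a grid extend this to the supremum.

To apply this, let $\phi$ be a centred stationary Gaussian field with spectral density $\lesssim p^{-2}\mathbb 1(0<|p|\le2\Lambda)$. Let $P_k$ be a Wick monomial of degree $k$ in $\phi,\bar\phi$. Its spectral density is bounded by a $k$-fold convolution, which is $\lesssim(|p|+1/L)^{-1}$ for $k=2$ and $\lesssim1$ for $k=3,4$. Write $P_k=I_k/V+\operatorname{div}A_k$, with $I_k=\int P_k$ and $A_k$ a gradient. Then $I_1=0$ and, except with negligible probability,

$$
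|I_2|\lesssim L^2,\quad |I_3|+|I_4|\lesssim L^{3/2},\quad \|A_1\|_\infty\lesssim L^{1/2},\quad \|A_2\|_\infty+\|A_3\|_\infty\lesssim1. \tag{6}
$$

We first evaluate a reference integral. Call a mode *soft* if $0<|j|\le L^{1/3}$ and *hard* if $|j|>L^{1/3}$. There are $M=O(L)$ soft modes, and

$$
\sum_{\rm soft}p^2=O(L^{-1/3}),\qquad\sum_{\rm soft}p^{-2}=O(L^{7/3}),\qquad\sum_{\rm hard}p^{-4}=O(L^{11/3}).
$$

A configuration $\alpha=(z,n)$ consists of soft amplitudes $z_p\in\mathbb C$ and hard occupations $n_p$. The measure $d\alpha$ is $\prod d^2z_p/\pi$ times counting measure. With $\phi_z=V^{-1/2}\sum z_pe^{ipx}$, put

$$
Y=g\rho_0\Big(2\|\operatorname{Re}\phi_z\|_2^2-\sum_{\rm soft}\frac T{p^2}\Big),\qquad
\mathcal E=W+\sum_{\rm soft}p^2|z_p|^2+Y+\sum_{\rm hard}p^2n_p ,
$$

and $x(\alpha)=(N-\sum|z_p|^2-\sum n_p-N_*)/L^2$. Let $\tilde{\mathcal E}$ be $\mathcal E$ with $Y$ and $p^2$ replaced by

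$$
\tilde Y=\min(Y,\Lambda^2),\qquad h(p)=\min(p^2,\ \Lambda^2/4+p^2/L^2).
$$

Under the probability $P_B\propto e^{-\beta\mathcal E}d\alpha$, the $n_p$ are independent and geometric. The fields $\operatorname{Re}\phi_z$ and $\operatorname{Im}\phi_z$ are independent and Gaussian, with mode variances $T/[2(p^2+2g\rho_0)]$ and $T/(2p^2)$.

**Lemma 1.** *Let $\Xi(E)=T^2ZD\,e^{\beta(E-W)}(2\pi\sigma_E^2)^{-1/2}$. Then*

$$
\int(E-\mathcal E-F(x))_+\,d\alpha=\Xi(E)\big[\mathbb E e^{-\beta F(X_\kappa)}+\tilde O(\varepsilon)\big]. \tag{7}
$$

*Sets of negligible $P_B$-probability, and the set $\{\mathcal E<E-\Lambda^2\}$, contribute a negligible fraction. Equation (7) also holds with $\tilde{\mathcal E}$.*

*Proof.* The function $\tau(y)=y_+e^{-\beta y}$ has bounded variation and integral $T^2$. The integrand is $e^{\beta(E-\mathcal E-F)}\tau(E-\mathcal E-F)$. Gaussian integration gives

$$
\int e^{-\beta(\mathcal E-W)}d\alpha=ZD\,[1+O(\lambda^2L^{-1/3})].
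$$

The claim about excluded sets follows.

We have $\tilde{\mathcal E}\le\mathcal E$, with equality unless $Y>\Lambda^2$ or a mode with $|p|>\Lambda/2$ is occupied. The first event has $e^{-\beta(\tilde{\mathcal E}-W)}$-weight at most $CZe^{-\beta\Lambda^2}$, and $D\ge1$. The second has negligible relative weight, because $\sum_{|p|>\Lambda/2}e^{-\beta h(p)}$ is negligible. So it suffices to treat $\mathcal E$.

Bernstein's inequality for independent variables gives $|\sum(n_p-\bar n_p)|\lesssim L^{11/6}$ except with negligible probability. At the price of a shift $\tilde O(L^{-1/6})$ in $F$, we may thus replace $x$ by its value $x_s(z)$ at $n_p=\bar n_p$. In normal modes, $x_s$ is the soft part of (3) plus a constant $O(\lambda L^{-1/3})$. Hence $\mathbb E|x_s-X_\kappa|\le CL^{-1/6}$.

It remains to sum over $n$. Let $E_h=\sum_{\rm hard}p^2(n_p-\bar n_p)$. Its variance is $\sigma_E^2(1+O(L^{-2}))\asymp V$. The logarithm of its characteristic function has third and fourth derivatives $O(V)$ in a fixed neighbourhood of zero. Moreover, for $|t|\le L^{1/2}$, a Riemann sum estimate gives

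$$
|\mathbb Ee^{itE_h}|\le\exp\Big[-c\sum_{1\le|p|\le2}\sin^2(tp^2/2)\Big]\le e^{-c'V\min(t^2,1)} .
$$

By Esseen's smoothing inequality [16] with cutoff $L^{1/2}$, the distribution function of $E_h$ differs from its one-term Edgeworth expansion by $O(\sigma_E^{-1}L^{-1/2})$, uniformly. Therefore, for all $y$,

$$
\mathbb E\,\tau(y-E_h)=T^2(2\pi\sigma_E^2)^{-1/2}\big[1+O(L^{-1/2}+y^2/V)\big].
$$

The value of $y$ that we need depends only on $z$, and $\mathbb Ey^2\lesssim\lambda^2L^2$. Averaging over $z$ gives (7). ∎

The lower bound on (4) comes from trial states. As in [13] we use a Jastrow factor, which we adjust so that it changes norms only at second order.

**Lemma 2.** $R(E,0)\ge\Xi(E)\,[1-\tilde O(\varepsilon)]$.

*Proof.* Given $\alpha$, put $N'=N-\sum n_p$ and $Vr^2=N'-\sum|z_p|^2$, and suppose $r^2>0$. Let $\psi_\alpha$ be the normalized state with hard occupations $n$ and with $N'$ atoms in the orbital $(r+\phi_z)/\sqrt{N'}$, where $r>0$. By Schur's lemma, the integral of $|\psi_\alpha\rangle\langle\psi_\alpha|$ over $z$ is $N'!\,N'^M/(N'+M)!$ times the projection on the sector $n$. Hence $\int|\psi_\alpha\rangle\langle\psi_\alpha|\,d\alpha\le1$.

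By Lemma 1 and the Gaussian bounds we may restrict to those $\alpha$ for which $E-\Lambda^2\le\mathcal E\le E$, no mode with $|p|>\Lambda$ is occupied, and

$$
|z_p|^2\lesssim p^{-2},\quad\|\phi_z\|_\infty\lesssim L^{-1/3},\quad\Big|\int|\phi_z|^2\operatorname{Re}\phi_z\Big|\lesssim L^{3/2},\quad\Big|\sum(n_p-\bar n_p)\Big|\lesssim L^{11/6}.
$$

The cubic integral equals its Wick ordered version, because $\int\phi_z=0$. For these $\alpha$ we have $V|r^2-\rho_0|\lesssim L^{7/3}$.

Let $\langle\cdot\rangle$ be the expectation in $\psi_\alpha$, and $\varrho_k$ its $k$-point densities. By (5), $\varrho_k\le C$ for $k\le6$. Their frequencies are $O(\Lambda)$, so their second derivatives are $\lesssim1$. Separating the hard modes from the others and using (5) again,

$$
\begin{aligned}
\int\varrho_2(x,x)dx&\le\int|r+\phi_z|^4+\frac{2(N^2-N'^2)}V\\
&\le2V-Vr^4+2r^2\operatorname{Re}\!\int\phi_z^2+4r\!\int|\phi_z|^2\operatorname{Re}\phi_z+\int|\phi_z|^4 .
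\end{aligned}
$$

Since $-r^4\le-\rho_0^2+2\rho_0(\rho_0-r^2)$, this gives

$$
\langle H_0\rangle+\frac g2\int\varrho_2(x,x)dx\le\mathcal E+\tilde O(\varepsilon). \tag{8}
$$

The variance of $H_0$ is at most $\sum p^4|z_p|^2\lesssim1$, and $|Y|\lesssim\lambda L^{1/3}$. So $\|(E-W-H_0)\psi_\alpha\|\lesssim\lambda L^{1/3}$.

Let $b=L^{-5/6}$ and $\eta=L^{-1/6}$. Take $f=f_0$ for $|x|\le b$, and interpolate linearly to $1$ at $|x|=2b$. On $2b\le|x|\le3b$ add a tent function of height $O(a/b)$, chosen so that $d=f^2-1$ has integral zero. Put $f=1$ beyond $3b$. With $u=2|\nabla f|^2+vf^2$,

$$
\int u\le g+\frac{Ca^2}b,\quad\int|d|\le Cab^2,\quad\int d^2\le Ca^2b,\quad\Big(\int|\nabla f|\Big)^2\le Cab^3 .
$$

Let $e$ run over pairs of atoms, and set

$$
\theta=\sum_ed_e,\qquad\theta_e=\theta-d_e,\qquad J=\exp[-\tfrac12(\theta-\eta)_+]\prod_ef_e .
$$

Then $J^2\le\exp\min(\theta,\eta)$. Use $\ln(1+d)\ge d-d^2$ if all $d_e\ge-\frac12$, and $\sum d_e^2\ge\frac14$ otherwise. In both cases

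$$
J^2\ge1+\theta-\theta^2/\eta-8\sum d_e^2,\qquad(J^2-1)^2\le C\Big(\theta^2+\sum d_e^2\Big).
$$

Also $J^2/f_e^2\le\exp\min(\theta_e,2)\le1+\theta_e+2\theta_e^2$. On $\{\theta>\eta\}$, differentiating the exponential only multiplies each $\nabla f_e$ by $1-f_e^2\in[-1,1]$. Therefore

$$
|\nabla J|^2+UJ^2\le\sum_eu_e(1+\theta_e+2\theta_e^2)+C\sum_{i,l,m\ \rm distinct}|\nabla f_{il}||\nabla f_{im}| .
$$

In each term linear in $d$, integrate first over an atom that occurs only in $d$. Since $d$ is even and has integral zero, $|\langle\theta\rangle|\lesssim Vab^4$ and $|\sum\langle u_e\theta_e\rangle|\lesssim gV\cdot Vab^4$.

For the quadratic terms, $\varrho_k\le C$ gives

$$
\langle\theta^2\rangle+\Big\langle\sum d_e^2\Big\rangle\le C[Va^2b+(Vab^2)^2]\le C\lambda^2L^{-4/3}.
$$

The same bound multiplied by $gV$ holds for $\sum\langle u_e\theta_e^2\rangle$. The three-body sum contributes $O(Vab^3)$. Finally, $\sum\langle u_e\rangle\le\frac g2\int\varrho_2(x,x)+\tilde O(gV(a/b+b^2))$.

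Insert these bounds and (8) into the identity

$$
\langle J\psi_\alpha,(E-H)J\psi_\alpha\rangle=W\langle J^2\rangle+\operatorname{Re}\langle J^2\psi_\alpha,(E-W-H_0)\psi_\alpha\rangle-\langle|\nabla J|^2+UJ^2\rangle .
$$

Since $0\le W\le gV\le C\lambda L$, the result is at least $E-\mathcal E-\varepsilon'$, with $\varepsilon'=\tilde O(\varepsilon)$.

Now let $\gamma=e^{-\eta}J\big(\int|\psi_\alpha\rangle\langle\psi_\alpha|d\alpha\big)J$, where the integral is over the retained $\alpha$ with $\mathcal E\le E-\varepsilon'$. Then $0\le\gamma\le1$, so $\operatorname{Tr}(E-H)_+\ge\operatorname{Tr}\gamma(E-H)$. Lemma 1 with the constant $F=\varepsilon'$ finishes the proof. ∎

For the opposite bound we first replace $v$ by a smooth interaction of strength $g$. We do this by completing squares, an idea taken from work on the ground state [17].

Let $s(p)=s_0(|p|/\Lambda)\in[0,1]$ be smooth, equal to $1$ for $|p|\le\Lambda$ and to $0$ for $|p|\ge2\Lambda$. Put

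$$
a_x[m]=V^{-1/2}\sum_pm(p)e^{ipx}a_p,\qquad b_x=a_x[s]^2,\qquad \mathcal I=\int b_x^*b_x\,dx .
$$

Let $H_h=\sum h(p)a_p^*a_p$, and let $N_>$ count the atoms with $|p|>\Lambda$. Divide the box into $\lfloor L\rfloor^3$ equal cubes, with $\nu_c$ atoms in the cube $c$, and put $\mathcal K=\sum_c\nu_c^3$.

**Lemma 3.** $H\ge H_h+\frac g2\mathcal I-\Lambda^C\big[L^{-1/4}(1+N_>)+\lambda^2L^{-15/4}\mathcal K\big]$.

*Proof.* We may assume $v$ bounded, because the scattering length of $\min(v,n)$ increases to $a$. Then $\mu=vf_0\ge0$ satisfies $\int\mu=g$ and $1-f_0=\mu*(8\pi|x|)^{-1}$.

For a unit vector $\psi$ put $\mathcal T(m,m')=\operatorname{Re}\int\langle a_x[m]a_x[m']\psi,b_x\psi\rangle dx$. Expanding $\frac12\iint v(y)\|(a_{x+y}a_x-f_0(y)b_x)\psi\|^2\ge0$ gives

$$
\langle U\rangle\ge\mathcal T(\hat\mu s,1)+\mathcal T(\hat\mu(1-s),1)-\tfrac12\Big(\int\mu f_0\Big)\langle\mathcal I\rangle. \tag{9}
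$$

We shall use the following locality bound. A two- or three-body potential bounded by $\prod(1+|x_i-x_1|)^{-4}$ has total energy at most $C\mathcal K$, since $3\nu\nu'\nu''\le\nu^3+\nu'^3+\nu''^3$. Smoothed fields reduce to this case through

$$
\|a_x[m]\chi\|^2\le\|\check m\|_1\int|\check m(x-y)|\,\|a_y\chi\|^2dy .
$$

In particular $\langle\mathcal I\rangle\lesssim\langle\mathcal K\rangle$. After normal ordering, $\int\|a_x[m']^*b_x\psi\|^2\lesssim\langle\mathcal K\rangle$ for $m'=s$ and for $m'=s_6:=s(\cdot/6)$. For these $m'$, therefore, $|\mathcal T(m,m')|^2\lesssim\langle\sum m^2a_p^*a_p\rangle\langle\mathcal K\rangle$.

Momentum conservation gives

$$
\mathcal T(\hat\mu s,1)=\mathcal T(\hat\mu s,s_6)=g\langle\mathcal I\rangle+g\,\mathcal T(s_6-s,s)+\mathcal T((\hat\mu-g)s,s_6).
$$

As $|\hat\mu(p)-g|\le gr_v|p|$, the last two terms are $\tilde O(g\langle1+N_>\rangle^{1/2}\langle\mathcal K\rangle^{1/2})$. This is an allowed error.

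Next put $\Phi_p=V^{-1/2}\int e^{-ipx}a_x^*b_x\psi\,dx$. Then $\mathcal T(m,1)=\operatorname{Re}\sum m(p)\langle a_p\psi,\Phi_p\rangle$. Completing the square in each mode gives

$$
\langle H_0-H_h\rangle+\mathcal T(\hat\mu(1-s),1)\ge-\frac14\sum_pG(p)\|\Phi_p\|^2,
$$

where $G=\hat\mu^2G_0$ and $G_0=(1-s)^2/[(1-L^{-2})p^2-\Lambda^2/4]$. By the commutation relations,

$$
\sum_p G(p)\|\Phi_p\|^2=\check G(0)\langle\mathcal I\rangle+\iint\check G(x-y)\langle a_yb_x\psi,a_xb_y\psi\rangle. \tag{10}
$$

The symbol $G_0$ is smooth, and it differs from $(1-L^{-2})^{-1}(p^2+\Lambda^2)^{-1}$ by a function with $L^1$ norm $O(\Lambda)$. Hence

$$
\check G_0(x)\le\frac{1}{(1-L^{-2})4\pi|x|}+C\Lambda,\qquad|\check G_0(x)|\lesssim\frac1{|x|(1+|x|)^{10}} .
$$

Since $\check G=\mu*\mu*\check G_0$, we get $\check G(0)\le2\int\mu(1-f_0)+\tilde O(\lambda^2L^{-4})$. The last term of (10) is at most $\iint|\check G(x-y)|\,\|a_yb_x\psi\|^2\lesssim g^2\langle\mathcal K\rangle$, by the locality bound.

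Up to allowed errors, the total coefficient of $\langle\mathcal I\rangle$ is thus $g-\frac12\int\mu f_0-\frac12\int\mu(1-f_0)=g/2$. ∎

We now extract $W+Y$ from $\mathcal I$. Identify the $N$-atom space with the states of the modes $p\ne0$ that contain at most $N$ atoms. Let $\Gamma$ be the Gibbs state of $H_h$ on the whole Fock space of these modes. Its partition function is $Z$ up to a negligible relative error.

For an $N$-atom state $\omega$ let $S=\operatorname{Tr}\omega(\ln\omega-\ln\Gamma)$. The entropy inequality $\omega(A)\le S+\ln\operatorname{Tr}\Gamma e^A$, together with $|N_*-\rho_0N|\le C\lambda L^2$, gives

$$
\omega(N_>)\le S+1,\qquad\omega(|X|)\le C(S+\lambda). \tag{11}
$$

Measure the modes $|p|\le2\Lambda$, including $p=0$, in coherent states. Then rotate all outcomes $z_p$ by the common phase that makes $z_0>0$. We write $\mathbb E_\omega$ for the resulting expectation.

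The comparison of quantum and classical entropies below follows [18]. Writing the field as a Gaussian plus a regular shift follows the variational approach to $\Phi^4_3$ [19].

**Lemma 4.** *If $S<\infty$, then*

$$
\tfrac g2\,\omega(\mathcal I)\ge W+\mathbb E_\omega\tilde Y-\tilde O\big(\lambda L^{-1/6}(1+S)\big),\qquad\mathbb E_\omega\tilde Y\ge-\tilde O\big(\lambda(1+\sqrt S)\big).
$$

*Proof.* On the sectors with more than $N$ excited atoms, extend the measurement by the plain coherent state measurement of the modes $0<|p|\le2\Lambda$. Since $\Gamma$ is diagonal in the occupations, its outcomes are independent complex Gaussians. Their variances are $c_p=(1-e^{-\beta h(p)})^{-1}\lesssim p^{-2}$.

Relative entropy decreases under measurement. Talagrand's inequality [20] states that a law with entropy $S$ relative to a standard Gaussian can be coupled to it with mean square distance at most $2S$. So we can write

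$$
\Psi:=V^{-1/2}\sum s(p)z_pe^{ipx}=r+\chi,\qquad\chi=\phi+w,\qquad\mathbb E\,\Theta\lesssim S,\quad\Theta:=\|\nabla w\|_2^2 .
$$

Here $r>0$ is constant in space, $\int\phi=\int w=0$, and $\phi$ is Gaussian with spectral density $s^2c_p$.

Put $c_0=V^{-1}\sum s^2$, $\sigma=\mathbb E|\phi(x)|^2=c_0+1-\rho_0+O(1/V)$ and $m=\|\Psi\|_2^2/V$. Given the occupations, the $|z_p|^2$ are independent Gamma variables of shape $n_p+1$. With (11) this gives

$$
|\mathbb E(m-1-c_0)|+\mathbb E(m-1-c_0)^2\lesssim(1+S)/V. \tag{12}
$$

It also gives $\mathbb Em^2\lesssim1$, and $m\le4+2c_0$ except with probability $e^{-V}$.

Antinormal ordering yields $\omega(\mathcal I)=\mathbb E\int(|\Psi|^4-4c_0|\Psi|^2+2c_0^2)$. Define $B=2\|\operatorname{Re}\chi\|_2^2-\sigma V$ and $B'=\|\chi\|_2^2-\sigma V$. Expanding, with Wick ordering relative to $\sigma$, we find

$$
0\le\int|\Psi|^4-Vm^2=2\sigma Vm-\sigma^2V+Q, \tag{13}
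$$

$$
Q=2r^2B+4r\operatorname{Re}\!\int{:}|\chi|^2\chi{:}+\int{:}|\chi|^4{:}-B'^2/V .
$$

At $m=1+c_0$ the polynomial $m^2+(2\sigma-4c_0)m+2c_0^2-\sigma^2$ equals $2-(1+c_0-\sigma)^2$. So (12) gives

$$
\tfrac g2\,\omega(\mathcal I)\ge W+\tfrac g2\,\mathbb EQ-\tilde O(g(1+S)).
$$

We now compare $\frac g2Q$ with $\tilde Y$ pointwise. We may assume (6) and $m\lesssim1$. Indeed $Q\ge-2\sigma Vm$ and $\tilde Y\le\Lambda^2$, so events of negligible probability cost a negligible amount. Then $r\lesssim1$ and $\|w\|_2^2\lesssim\min(V,L^2\Theta)$.

Insert $\chi=\phi+w$ in $Q$. The terms without $\phi$ add up to

$$
Q_0=\int\big(2r\operatorname{Re}w+|w|^2-\|w\|_2^2/V\big)^2\ge0,
$$

and the triangle inequality gives $\|w\|_4^2\lesssim\sqrt{Q_0}+L\sqrt\Theta$. For the other terms, integrate by parts and use (6). With $w^k$ standing for any monomial of degree $k$ in $w,\bar w$,

$$
\Big|\!\int\! P_1w\Big|\lesssim L^2\sqrt\Theta,\qquad\Big|\!\int\! P_2w\Big|+\Big|\!\int\! P_3w\Big|\lesssim L^{3/2}\sqrt\Theta,
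$$

$$
\Big|\!\int\! P_1w^2\Big|+\Big|\!\int\! P_2w^2\Big|\lesssim L^{3/2}\Theta,\qquad\Big|\!\int\! P_1w^3\Big|\lesssim\sqrt{L\Theta}\,\|w\|_4^2 .
$$

In particular,

$$
\big|B-2\|\operatorname{Re}w\|_2^2\big|+\big|B'-\|w\|_2^2\big|\lesssim L^2(1+\sqrt\Theta). \tag{14}
$$

As $\|w\|_2^2/V\lesssim\sqrt{\Theta/L}$, this implies $|B'^2-\|w\|_2^4|/V\lesssim L^{3/2}(1+\Theta)$. Altogether,

$$
\big|Q-Q_0-2r^2(B-2\|\operatorname{Re}w\|_2^2)\big|\lesssim L^{3/2}(1+\Theta)+\sqrt{L\Theta Q_0}. \tag{15}
$$

Suppose first that $\Theta>L^{1/2}$. The last term of (15) is absorbed by $Q_0$ at a cost $\tilde O(L\Theta)$. By (14), $gQ\ge-\tilde O(\lambda L^{-1/4}\Theta)$. Since $\tilde Y\lesssim L^{-1/2}\Theta$, we get $\frac g2Q\ge\tilde Y-\tilde O(\lambda L^{-1/4}\Theta)$.

Suppose next that $\Theta\le L^{1/2}$. Sobolev's inequality gives $\|w\|_3^3\le C(L\Theta)^{3/2}$ and $\|w\|_4^4\le CL\Theta^2$. Hence $Q_0\lesssim L^2\Theta$, and (15) yields $|Q-2r^2B|\lesssim L^{7/4}(1+\Theta)$. We also have

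$$
r^2-\rho_0=m-1-c_0-B'/V+O(1/V),\qquad|B|+|B'|\lesssim L^2(1+\Theta).
$$

Thus

$$
\big|\tfrac g2Q-g\rho_0B\big|\lesssim\lambda L^{-1/4}(1+\Theta)+\lambda L^{1/2}|m-1-c_0| .
$$

Split $B$ into its soft and hard Fourier parts. The soft part of $g\rho_0B$ is $Y+O(gM)$. The hard part of $B$ is at least

$$
2\|\operatorname{Re}\phi_{h}\|_2^2-2\,\mathbb E\|\operatorname{Re}\phi_{h}\|_2^2-4\,\||\nabla|^{-1}\phi_{h}\|_2\sqrt\Theta, \tag{16}
$$

where $\phi_h$ is the hard part of $\phi$. Except with negligible probability, this is at least $-\tilde O(L^{11/6}(1+\sqrt\Theta))$. Taking expectations and using (12) proves the first claim.

The bound (16) holds for the soft part of $B$ as well, with $\sum p^{-4}\le CL^4$. The Cauchy–Schwarz inequality then gives the second claim. ∎

The errors in Lemmas 3 and 4 are small in every state of the relevant energy that is sufficiently mixed. Call $\omega$ *admissible* if

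$$
\omega\le\Pi_{E+\lambda}/d\qquad\text{for some } d\ge L^{-20}Ze^{\beta(E-W)} .
$$

**Lemma 5.** *An admissible state satisfies $S\lesssim\lambda^2$ and*

$$
\omega(H)\ge\omega(H_h)+W+\mathbb E_\omega\tilde Y-\tilde O(\varepsilon). \tag{17}
$$

*Proof.* We first show that $\omega(\mathcal K)\lesssim\lambda^3V$. By the Feynman–Kac formula, the kernel of $e^{-\beta H}$ is at most that of $e^{-\beta H_0}$. So any event $A$ about positions satisfies

$$
\omega(A)\le e^{C\lambda L}Z^{-1}\operatorname{Tr}(e^{-\beta H_0}\mathbb 1_A)\le e^{C'\lambda L}\,P(A,\ N\text{ atoms in total}). \tag{18}
$$

Here $P$ is the quasi-free state with occupations $\bar n_p$ for $p\ne0$ and mean occupation $N$ for $p=0$. We used that it gives each value $N_0\le N$ a probability at least $1/[e(N+1)]$.

The state $P$ is a Gaussian mixture of coherent states $\Psi'$. Given $\Psi'$, the $\nu_c$ are independent Poisson variables with means $m_c=\int_c|\Psi'|^2$. If $\|\Psi'\|_2^2>2N$, a total of $N$ atoms has probability at most $e^{-cV}$. Otherwise the constant part of $\Psi'$ is bounded by $\sqrt2$.

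The $L^6$ norm of the nonconstant part has mean $O(V^{1/6})$. By Sobolev's inequality and $\bar n_p\le T/p^2$, it is a $C$-Lipschitz function of the underlying standard Gaussians. Gaussian concentration then gives $\sum m_c^3\le C(V+t^3)$, except with probability $e^{-t}$.

Finally, $\mathbb Ee^{\nu_c-2m_c}\le1$. So $y_c=(\nu_c-2m_c-\ln V)_+$ satisfies $\mathbb Ee^{y_c/2}\le1+1/V$, and $\sum y_c\le2t$ except with probability $e^{1-t}$. Take for $t$ a large multiple of $\lambda L$. Then (18) and $\mathcal K\le N^3$ give $\omega(\mathcal K)\lesssim\lambda^3V$.

Lemmas 3 and 4 and (11) now give (17) with the error $\tilde O(\lambda L^{-1/6}(1+S))$. The von Neumann entropy of $\omega$ is at least $\ln d$, and $\omega(H)\le E+\lambda$. Hence $S$ is finite and

$$
S\le\beta\big(\omega(H_h)-E+W\big)+C\Lambda\lesssim\lambda(1+\sqrt S)+\lambda L^{-1/6}(1+S).
$$

This forces $S\lesssim\lambda^2$, and (17) follows. ∎

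We can now state our first main result.

**Theorem 1.** *Assume (2), and let $\beta$ lie in a compact subset of $(\beta_c,\infty)$. Uniformly in $v$, in $\beta$, in $|E-E_\beta|\le L$ and in test functions $F$,*

$$
\Omega(E)=\frac{TZD\,e^{\beta(E-W)}}{\sqrt{2\pi\sigma_E^2}}\big[1+O(L^{-1/20})\big],\qquad\langle F(X)\rangle_{mc}=\mathbb EF(X_\kappa)+O(L^{-1/20}). \tag{19}
$$

*Proof.* Since $E\,\Omega(E)\ge R(E,0)$, Lemma 2 gives $\Omega(E)\ge L^{-5}Ze^{\beta(E-W)}$. So $\omega_E$ is admissible.

We argue as in the Berezin–Lieb inequality [21]. Measure the zero mode and the soft modes in coherent states, rotate as before, and discard $z_0$. Measure the occupations of the hard modes. This is a positive operator valued measure $\mathcal M(\alpha)d\alpha$ on the $N$-atom space. It gives the soft amplitudes the same law as in Lemma 4. With $N'=N-\sum n_p\ge0$,

$$
\operatorname{Tr}\mathcal M(\alpha)=\int_0^\infty e^{-t-|z|^2}\frac{(t+|z|^2)^{N'}}{N'!}\,dt\le1 .
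$$

The mean of $\sum_{\rm soft}p^2|z_p|^2+\sum_{\rm hard}h(p)n_p$ is $\omega_E(H_h)+\sum_{\rm soft}p^2$. The mean of $F(x)$ is $\omega_E(F(X))+O(L^{-1/2})$, because $\sum|z_p|^2$ differs from the number of soft atoms by $O(M+\sqrt N)$ in mean. By (17),

$$
\begin{aligned}
R(E,F)-\tilde O(\varepsilon)\,\Omega(E)&\le\int(E-\tilde{\mathcal E}-F(x))\operatorname{Tr}[\Pi_E\mathcal M(\alpha)]\,d\alpha\\
&\le\int(E-\tilde{\mathcal E}-F(x))_+\,d\alpha .
\end{aligned}
$$

Combine this with (4) and Lemmas 1 and 2. The choice $F=-1$ shows that $\Omega\le C\,\Xi$. For general $F$ we then have

$$
\frac{\Omega(E)}{\Xi(E)}\,\omega_E(F(X))\ge1-\mathbb Ee^{-\beta F(X_\kappa)}-\tilde O(\varepsilon). \tag{20}
$$

Apply (20) to $\pm\sqrt\varepsilon F$ and expand the exponential. This gives

$$
\frac{\Omega(E)}{\beta\,\Xi(E)}\,\omega_E(F(X))=\mathbb EF(X_\kappa)+\tilde O(\sqrt\varepsilon),\qquad\sqrt\varepsilon=L^{-5/96}.
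$$

Taking $F=1$ gives the formula for $\Omega$, and the law of $X$ in $\omega_E$ follows.

For a shell with $\delta_0\le\delta\le\Lambda^2$, subtract the results at $E_\beta$ and $E_\beta-\delta$. For $\delta>\Lambda^2$, the levels below $E_\beta-\Lambda^2$ are a negligible fraction of all levels. ∎

Convergence of the law does not yet give the variance, because $|X|$ can be of order $L$. The missing fact is that $N_0$ hardly connects distant energies, even for hard spheres.

**Lemma 6.** *If $\int(1+|t|)|\hat q(t)|dt<\infty$ and $\int|t\hat q(t)|dt\lesssim1$, then $\|(1-\Pi_{E+\lambda})\,q(X)\,\Pi_E\|\lesssim\lambda^{-1/2}$.*

*Proof.* Let $\vartheta$ be the function of the distance from $x_1$ to its nearest neighbour that is $0$ up to $r_v$, linear up to $2r_v$, and $1$ beyond. For $(N-1)$-atom states $\varphi$ put

$$
A^*\varphi=\sqrt{N/V}\ \mathrm{Sym}[\vartheta\,\varphi(x_2,\dots,x_N)].
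$$

Then $\|A\|\le\sqrt N$ and $\|A-a_0\|\le C(Nr_v^3)^{1/2}$. Both $A$ and $A^*$ preserve finiteness of the energy. Since $\vartheta\,v(x_1-x_l)=0$, we have as quadratic forms

$$
\langle\chi,HA^*\varphi\rangle-\langle A\chi,H\varphi\rangle=\sqrt{N/V}\int(\varphi\nabla\bar\chi-\bar\chi\nabla\varphi)\cdot\nabla\vartheta. \tag{21}
$$

Only atom 1 and its nearest neighbour enter $\nabla\vartheta$. For each $l\ge2$ we have $\int|\nabla_l\vartheta|^2dx_1\le Cr_v$. On the scale $2r_v$, an atom is the nearest neighbour of at most twelve others. By the symmetry of $\chi$, the components of $\nabla\chi$ that occur in (21) therefore have squared norm at most $13\langle\chi,H\chi\rangle/N$. So the modulus of (21) is at most

$$
C\sqrt{Nr_v}\ \|(1+H/N)^{1/2}\chi\|\,\|(1+H/N)^{1/2}\varphi\| .
$$

Taking $\chi,\varphi$ in the range of $\mathcal G=N^2(N+H)^{-1}$, we obtain $\|[\mathcal G,A^*]\|\le C\sqrt{Nr_v}$. Hence $\tilde X=(A^*A-N_*)/L^2$ satisfies $\|[\mathcal G,\tilde X]\|\le C\sqrt\lambda$ and $\|\tilde X-X\|\le1/L$. The Fourier representation of $q$ gives

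$$
\|[\mathcal G,q(\tilde X)]\|\lesssim\sqrt\lambda,\qquad\|q(\tilde X)-q(X)\|\lesssim1/L .
$$

The spectrum of $\mathcal G$ on the range of $\Pi_E$ lies at least $c\lambda$ above its spectrum on the range of $1-\Pi_{E+\lambda}$. So the block $K=(1-\Pi_{E+\lambda})q(\tilde X)\Pi_E$ equals $-\int_0^\infty e^{t\mathcal G}[\mathcal G,K]e^{-t\mathcal G}dt$, and $\|K\|\lesssim\sqrt\lambda/\lambda$. ∎

This leads to our second main result.

**Theorem 2.** *Under the assumptions of Theorem 1, $\langle N_0\rangle_{mc}=N_*+O(L^{2-1/50})$, and the variance is given by (1). The same mean, variance and law of $X$ hold in the canonical ensemble at inverse temperature $\beta$.*

*Proof.* The variable $X_\kappa$ has exponential tails, uniformly in $\kappa$. So (20) with $F(x)=-\min(1,(|x|-\Lambda^2)_+)$ gives

$$
\omega_E(|X|>\Lambda^2+1)\lesssim\varepsilon. \tag{22}
$$

We have $|X|\le2L$. Choose a smooth $q$ with $0\le q(x)\le|x|$ that vanishes for $|x|\le\Lambda^2+1$, equals $|x|$ for $\Lambda^2+2\le|x|\le2L$, and returns to zero on the scale $L$. Then $|t\hat q(t)|\lesssim\min(L,|t|^{-1},t^{-2})$, so Lemma 6 applies.

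Let $q_c=\Pi_{E+\lambda}\,q(X)\,\Pi_{E+\lambda}\ge0$. The normalized projection on any subspace of the range of $\Pi_{E+\lambda}$ with dimension at least $L^{-5}\Omega(E)$ is admissible. By (11) and Lemma 5, it gives $q_c$ a mean at most $x_*=\tilde O(\lambda^2)$. Hence fewer than $L^{-5}\Omega(E)$ eigenvalues of $q_c$ exceed $x_*$.

Now $q_c^2\le x_*q_c+4L^2\,\mathbb 1(q_c>x_*)$. With Lemma 6 and then (22),

$$
\omega_E(q^2)\lesssim\lambda^{-1}+\lambda^2\,\omega_E(q)\lesssim\lambda^{-1}+\lambda^2\sqrt{\varepsilon\,\omega_E(q^2)} .
$$

Since $\lambda^4\varepsilon=\lambda^{-1}$, we conclude that $\omega_E(q^2)\lesssim\lambda^{-1}$.

Clipping $X$ at $\pm(\Lambda^2+2)$ changes both $X$ and $X^2$ by at most $q(X)^2$. The clipped functions are test functions up to powers of $\Lambda$. Therefore

$$
\omega_E(X)=\tilde O(\lambda^{-1}),\qquad\omega_E(X^2)=\mathbb EX_\kappa^2+\tilde O(\lambda^{-1}).
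$$

Shells follow by subtraction as before, and computing $\mathbb EX_\kappa^2$ from (3) gives (1).

The canonical state is the mixture of the $\omega_E$ with weight $e^{-\beta E}\Omega(E)dE$. Since $H\ge H_0$, we have $\Omega(E)\le Z(\beta')e^{\beta'E}$ for every $\beta'>0$. Thus, for small fixed $c$, the energies with $|E-E_\beta|>cV$ have exponentially small relative weight.

For the other energies use (19) at the $\beta'$ with $E_{\beta'}=E$. The function $\ln Z(\beta')+(\beta'-\beta)E$ has its maximum at $E_\beta$, and its second derivative in $E$ is at most $-c'/V$. The derivative of $\ln D-\beta'W$ is $O(\lambda L/V)$. So energies with $|E-E_\beta|>\Lambda L^{3/2}$ have negligible weight. On the remaining interval $N_*/L^2$, $T$ and $\kappa$ vary by $\tilde O(L^{-1/2})$, which is within the stated errors. ∎

We can now compare the earlier predictions with the exact asymptotics. The two sums in (1) come from the phase and from the amplitude of the condensate. At $\kappa=0$ they are equal, and we recover the ideal gas. For $\kappa\to\infty$, which (2) allows, the box is much larger than the healing length and the amplitude part disappears. In ordinary units,

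$$
\langle\delta^2N_0\rangle_{mc}\simeq\frac1{8\pi^4}\Big(\sum_{j\ne0}|j|^{-4}\Big)\Big(\frac{mk_BT}{\hbar^2}\Big)^2V^{4/3}.
$$

This is the value predicted in [6], one half of the ideal gas value. The third cumulant of (3) is negative and bounded away from zero, so no limit law is Gaussian. The two ensembles agree at order $V^{4/3}$, as predicted in [9].

In the model of [5] every excited level is raised by $g\rho_0=\kappa\Delta/2$. In our regime its variance is, to leading order, $(T/\Delta)^2\sum(j^2+\kappa/2)^{-2}$. This agrees with (1) to first order in $\kappa$. For large $\kappa$ it is too small by a factor of order $\sqrt\kappa$, which accounts for the normal scaling found there. The term missing from that model is the pair term $\operatorname{Re}z_pz_{-p}$ in $Y$, which removes the gap from the phase modes.

To summarize, we have derived the level count and the condensate statistics of an isolated dilute Bose gas from its microscopic Hamiltonian. The variance is anomalous throughout the crossover from the ideal gas to the phonon regime, and it depends on the potential only through the scattering length.

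The exponent in (2) has not been optimized. The proof does not cover the thermodynamic limit at fixed scattering length, or the critical region. In both cases the cubic and quartic terms in (13) are no longer small, and treating them is the natural next step.
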